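\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\sz}{\mathfrak{s}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks[2]

\title{Global continuation of water waves\\ beyond a splash singularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

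\begin{document}
\maketitle

\begin{abstract}
In this paper we continue water waves past a splash. We consider a smooth wave in a periodic tank, in two or three dimensions, whose surface touches itself at a nondegenerate point. We show that it extends for all time as a weak solution of the free boundary Euler equations whose energy does not increase. The water occupies an open set and the pressure vanishes in the vacuum. The continuation is not unique: it may conserve the energy, or lose it at any initial rate below the one predicted by Wagner's theory of impact.
\end{abstract}

\section{Introduction}

The water waves problem describes a perfect incompressible fluid of density one which occupies a moving region $\Omega(t)$, is surrounded by vacuum and is subject to gravity $g\ge0$. We place the fluid in the periodic tank $Q=\T^{d-1}\times(0,L)$, $d=2,3$. The velocity and the pressure satisfy
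\begin{equation}\label{euler}
u_t+u\cdot\nabla u+\nabla p=-ge_d,\qquad \dv u=0\qquad\text{in }\Omega(t).
\end{equation}
The free surface moves with the fluid and $p=0$ on it, while $u_d=0$ on the bottom and on the lid. Let $\chi$ be the indicator function of the water. For smooth solutions, \eqref{euler} and the boundary conditions are equivalent to
\begin{equation}\label{weak}
\chi_t+\dv(\chi u)=0,\qquad (\chi u)_t+\dv(\chi u\otimes u)+\nabla(\chi p)=-g\chi e_d ,
\end{equation}
and the energy $E(t)=\int_Q\chi\,(\frac12|u|^2+gx_d)\,dx$ is conserved.

A \emph{weak solution} on $[t_0,\infty)$ consists of an open set $\Omega\subset(t_0,\infty)\times Q$ with indicator $\chi$, a velocity $u\in L^\infty_tL^2_x$ and a pressure $p\in L^1_{loc}([t_0,\infty)\times\overline Q)$ which satisfy \eqref{weak} and the initial condition in the sense of distributions. The test functions are smooth and compactly supported in $[t_0,\infty)\times\overline Q$, and the test vector fields are tangent to the walls. These fields are not required to be divergence free, so the absence of pressure in the vacuum is part of the definition. The first equation gives $\dv u=0$ in $\Omega$.

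Smooth solutions exist for a short time \cite{Wu}; see \cite{Lannes} for a survey. They may turn over \cite{CCFGL}, and Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} discovered that they may end in a splash, in which the surface touches itself while remaining smooth. They studied the structural stability of this scenario in \cite{Stab}. Coutand and Shkoller \cite{CS} obtained splashes in three dimensions and with vorticity, and Fefferman, Ionescu and Lie \cite{FIL} excluded them for interfaces between two fluids. All these works stop at the moment of contact. After it the smooth solution would put two pieces of water in the same place, and it is pointed out in \cite{CCFGG} that no physically meaningful classical solution remains. The impact itself has been described by formal asymptotics, beginning with Wagner \cite{Wagner}; see \cite{HOW,SK}.

In this paper we ask whether the equations have a solution after the splash which does not create energy. For a fluid that fills its container, convex integration \cite{DS1,DS2} gives global weak solutions \cite{Wie}. The energy inequality was obtained for a dense set of data in \cite{SW}, and very recently for all data on the torus in \cite{Adm}. The method has also been used for two fluids of positive density \cite{GKS} and for the Muskat problem \cite{CCF}, where it continues solutions beyond their breakdown \cite{CFM}. In these problems the pressure is unconstrained. Here it must vanish in the vacuum, and this condition is not preserved by averaging or by mollification. We know of no earlier weak solution of \eqref{weak} which continues a splash with the energy inequality.

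By a \emph{classical wave} on $[-T,0]$ we mean an irrotational solution of \eqref{euler} whose flow map $X^0:[-T,0]\times M\to\overline Q$ and Lagrangian pressure $\pi^0=p\circ X^0$ are smooth. Here $M$ is a compact manifold with boundary, not necessarily connected, and $X^0(t)$ is an embedding for $t<0$ and an immersion for $t=0$. The water may rest on the bottom, but the free surface stays away from the walls.

\begin{definition}\label{defsplash}
A classical wave ends in a \emph{nondegenerate splash} if $X^0(0)$ is injective except at two points $a_\pm$ of the free boundary, which have the same image, and the following holds. In orthonormal coordinates $(y,z)\in\R^{d-1}\times\R$ centered at that image, with $n=\nabla z$, the two sheets of water are $\{z>f_+(y)\}$ and $\{z<f_-(y)\}$, where $f_\pm(0)=0$ and $\nabla f_\pm(0)=0$. The quadratic part $q(y)$ of $f_+-f_-$ is positive definite, and
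$$V=\big(X^0_t(0,a_-)-X^0_t(0,a_+)\big)\cdot n>0 .$$
\end{definition}

The simplest example is a round drop which falls on still water. Overturning examples are found by solving backwards in time from the splash, as in \cite{CCFGG,CS}. Our main result is the following.

\begin{theorem}\label{main}
Let a classical wave on $[-T,0]$, with energy $E_0$, end in a nondegenerate splash. There is a constant $D_W>0$, depending only on $q$ and $V$, such that for every $0<D<D_W$ there is $t_1>0$ with the following property. For every continuous function $\overline E$ on $[0,\infty)$ with
$$E_0-D\min(t,t_1)^{d/2}\le \overline E(t)\le E_0$$
there is a weak solution on $[-T,\infty)$ which coincides with the classical wave for $t\le0$ and satisfies $E(t)=\overline E(t)$ for almost every $t>0$. If $d=2$ and $q(y)=\kappa y^2/2$, then $D_W=\pi V^3/(2\kappa)$.
\end{theorem}

In particular there are infinitely many global continuations with nonincreasing energy, and one of them is conservative. The quantity $D_Wt^{d/2}$ is the energy which Wagner's theory assigns to the jets thrown out by the impact. If an arbitrarily small excess of energy is allowed, we need no information on how the wave breaks down.

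\begin{theorem}\label{second}
Let a classical wave be defined and embedded on $[-T,T']$, $T'>0$, and let $\ep>0$. There is a weak solution on $[-T,\infty)$ which coincides with it for $t\le0$ and satisfies $E(t)\le E_0+\ep$ for almost every $t$.
\end{theorem}

Under the Rayleigh--Taylor condition the energy inequality forces uniqueness before the splash (Proposition \ref{ws}). For such waves, uniqueness is therefore lost exactly at the moment of contact.

\begin{remark}
Our solutions are turbulent for $t>0$: the water is surrounded by a fine spray and its boundary is not smooth. We do not propose a rule to select one of them. We do not treat infinite depth or degenerate contacts, and we do not know whether $\ep$ can be removed from Theorem \ref{second}.
\end{remark}

The proof follows these lines. We construct an approximate solution with density $0<\rho<1$, and we measure its error in a norm which charges for the pressure only in proportion to the void fraction $1-\rho$. We show that an error of size $c$ can be removed at the price of an energy $Kc$. Near the splash, a regularized Wagner flow loses an energy of order $t^{d/2}$, and its error is an arbitrarily small fraction of that loss. The energy saved in this way pays for a second approximate solution, which exists for all time and has a uniformly small error.

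The article is organized as follows. In section 2 we pass from approximate to exact solutions. In sections 3 and 4 we bound the error near the splash and for all later times. In section 5 we prove the theorems.

\section{From approximate waves to weak solutions}

\subsection{Approximate waves and their error}

We reflect across the walls and work on the torus $\D=\T^{d-1}\times\R/2L\mathbb Z$, with the potential $G=g\dist(x_d,2L\mathbb Z)$. All the flows below are symmetric under $x_d\mapsto-x_d$. We give $\D$ one half of Lebesgue measure, so that integrals of even functions equal their integrals over $Q$. A symmetric solution on $\D$ restricts to a solution on $Q$, because a test field tangent to the walls reflects to a Lipschitz field.

We write $\nabla^s\vp$ for the symmetric gradient, $|\cdot|$ for the operator norm and $\Sigma^\circ$ for the traceless part of $\Sigma$. We denote by $k_h$ a radial mollifier supported in the ball of radius $h$. By Korn's inequality, $|\nabla^s\vp|\le1$ implies $\|\nabla\vp\|_{L^r}\le Cr$ for $r\ge2$. Hence, for $\gamma<1$ and $h<1/2$,
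\begin{equation}\label{korn}
[\vp]_{C^\gamma}\le C_\gamma,\qquad \|\nabla(\vp*k_h)\|_{L^\infty}\le C\log(1/h).
\end{equation}

An \emph{approximate wave} is a continuous pair $(\rho,m)$ with $0<\rho<1$ and $\rho_t+\dv m=0$, which is smooth on each closed piece of a locally finite partition of the time interval. We put
$$\E(t)=\int\frac{|m|^2}{2\rho}+\rho G,\qquad f=m_t+\dv\frac{m\otimes m}{\rho}+\rho\nabla G .$$
Let $c(t)>0$ and $\vartheta(t)\ge0$ be continuous on each piece. We say that the \emph{error is at most $c$, with tolerance $\vartheta$,} if $\int f\cdot\vp\le c(t)$ for every smooth $\vp$ such that
\begin{equation}\label{test}
|\vp|\le1,\qquad|\nabla^s\vp|\le1,\qquad|\dv\vp|\le1-\rho+\vartheta(t).
\end{equation}

Our approximate waves will be superpositions of paths $Z(t,\alpha)$: the density $\rho$ is the image of a measure $d\alpha$ under $Z$, and $m$ is the image of $Z_t\,d\alpha$. Then the continuity equation holds and $\E\le\int(\frac12|Z_t|^2+G(Z))\,d\alpha$. The momentum flux exceeds $m\otimes m/\rho$ by the covariance of $Z_t$ given $Z$. Thus, for $\vp$ as in \eqref{test} and any vector field $U$,
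\begin{equation}\label{super}
\int f\cdot\vp\le\int\big(Z_{tt}+\nabla G(Z)\big)\cdot\vp(Z)\,d\alpha+\int|Z_t-U(Z)|^2d\alpha .
\end{equation}

\begin{proposition}\label{hp}
Let $(\rho,m)$ be an approximate wave on $(0,\infty)$ with mass $M_0$, which converges weakly to $(\chi_0,\chi_0u_0)$ as $t\to0$. Suppose that its error is at most $c$ with tolerance $\vartheta$, and that $c/\vartheta$ is integrable near $0$. There is $K\ge1$, depending only on $Q$, $M_0$ and $E_0$, such that if $\overline E\le E_0+1$ is continuous and
\begin{equation}\label{budget}
\E(t)+K\Big(c(t)+\int_0^tc\Big)<\overline E(t)\qquad\text{for all }t>0,
\end{equation}
then there is a weak solution on $[0,\infty)$ with data $(\chi_0,u_0)$ and $E=\overline E$ almost everywhere.
\end{proposition}

The rest of the section proves this proposition.

\subsection{Writing the error as a stress}

By symmetry $\int f$ is horizontal, and $|\int f|\le Cc$. We translate the wave by the horizontal vector $Y(t)$ with $M_0Y''=-\int f$ and $Y(0)=Y'(0)=0$, which adds $\rho Y'$ to $m$ and $\rho Y''$ to $f$. The energy changes by at most $C\int_0^tc$, the error is at most $Cc$, and now $\int f=0$. Subtracting from $\vp$ its mean and using \eqref{korn}, we find that for all smooth $\vp$
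$$\int f\cdot\vp\le Cc\,\max\big(\|\nabla^s\vp\|_{L^\infty},\|\theta^{-1}\dv\vp\|_{L^\infty}\big),\qquad\theta=1-\rho+\vartheta .$$
By the Hahn--Banach theorem, at each time $f=-\dv(\sigma+\pi I)$, where $\sigma$ is a symmetric matrix of measures, $\pi$ is a measure and $\int|\sigma|+\theta|\pi|\le Cc$.

We may take $\sigma$ and $\pi$ continuous on each closed piece, at the price of doubling $C$. Indeed, every field in $L^r(\D)$, $r>d$, with mean zero is the divergence of a symmetric matrix field in $W^{1,r}\subset C^0$, given by a bounded linear operator. So we mollify $\sigma$ and $\pi$ and correct the remainder, which is small in $L^r$. The same pair, with a small correction, serves for nearby times, and we finish with a partition of unity in time and a symmetrization.

Put $\Sigma=\sigma+\pi I$, $u=m/\rho$ and $S=\rho u\otimes u+\Sigma$. Then
\begin{equation}\label{lin}
\rho_t+\dv m=0,\qquad m_t+\dv S=-g\rho e_d\qquad\text{in }Q.
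\end{equation}
We add one more variable $\lambda>0$, the spare energy per unit mass, and define
$$\ee=\tfrac12\rho|u|^2+\tfrac d2|\Sigma^\circ|+d^2(1-\rho)|\Sigma|+\lambda\rho,\qquad \sz=\rho(1+|u|^2+\lambda)+|\Sigma| .$$
The two middle terms of $\ee$ have integral at most $Cc$. If $K$ is large, \eqref{budget} therefore allows us to choose $\lambda=\lambda(t)>0$ so that
\begin{equation}\label{exact}
\int_Q(\ee+g\rho x_d)\,dx=\overline E(t).
\end{equation}
Since $\int|\Sigma|\le Cc(1+1/\vartheta)$ near $t=0$, the function $\sz$ is integrable on bounded time intervals. Hence \eqref{lin} holds in the weak sense, with its initial and boundary conditions. Note also that $\ee+\rho+|m|+|S|\le C\sz$.

\subsection{Separating the water from the vacuum}

We call $(\rho,m,S,\lambda)$ a \emph{mixed state} on an open set if it is continuous there, $\rho$ is smooth, $0<\rho<1$ and $\lambda>0$. Given a point $(t_0,x_0)$ where the velocity is $u_0$, we use the moving coordinates $s=t-t_0$, $y=x-x_0-su_0$, and the cylinders $\mathcal C=\{|s|<\ell,\ |y|<\ell\}$.

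\begin{lemma}\label{step}
There are $c_1,C>0$, depending only on $d$, with the following property. At each point of a mixed state, and for all small $\ell$, the state can be replaced on $\mathcal C$ by a bounded state, marked with $+$, such that:
\begin{enumerate}
\item[(i)] the change in $(\rho,m,S)$, extended by zero, solves \eqref{lin}, and $\int\ee\,dx$ and $\int\rho x_d\,dx$ are unchanged at every time;
\item[(ii)] up to a null set, $\mathcal C$ is the disjoint union of two open sets $W$ and $U^+$. The new state is mixed on $U^+$. On $W$ it is continuous, with $\rho^+=1$ and $\lambda^+>0$;
\item[(iii)] $\int_{U^+}\sz^+\le(1-c_1)\int_{\mathcal C}\sz$ and $\int_{\mathcal C}\sz^+\le C\int_{\mathcal C}\sz$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subscript $0$ denotes values at the point. We first build a periodic, piecewise constant state $(\tilde\rho,u_0,\tilde\Sigma,\tilde\lambda)(y)$. Its density is $1$ on a periodic open set $\omega$, and outside $\omega$ it is the constant which gives $\tilde\rho$ the average $\rho_0$. This constant will lie in $(0,\rho_0)$.

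If $\rho_0>1/2$, let $\omega$ be a periodic family of parallel slabs with volume fraction $(4\rho_0-1)/3>1/3$. Take $\tilde\Sigma=\Sigma_0$ and $\tilde\lambda=\lambda_0$.

If $\rho_0\le1/2$, write $\Sigma_0=\sum_i\sigma_ib_i\otimes b_i$ with $b_i$ orthonormal and indices modulo $d$. Let $\omega_i=\{b_{i+1}\cdot y\in(0,\alpha)+\mathbb Z\}$, and choose $\alpha$ so that $\omega=\bigcup\omega_i$ has volume fraction $\rho_0/2$. Take
$$\tilde\Sigma=\sum_i\sigma_i\alpha^{-1}\mathbf 1_{\omega_i}\,b_i\otimes b_i .$$
Then $(1-\tilde\rho)\tilde\Sigma=0$, and the average of $\frac d2|\tilde\Sigma^\circ|$ is at most $\frac{d^2}2|\Sigma_0|\le d^2(1-\rho_0)|\Sigma_0|$. We take $\tilde\lambda=\lambda_0$ outside $\omega$, and on $\omega$ the constant $\tilde\lambda\ge\lambda_0$ which gives $\tilde\ee$ the average $\ee_0$.

In both cases $\tilde\rho,\tilde\Sigma,\tilde\ee$ have averages $\rho_0,\Sigma_0,\ee_0$. The average of $\tilde\sz$ is at most $C\sz_0$, and that of $\tilde\sz\mathbf 1_{\omega^c}$ is at most $\frac23\sz_0$.

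Now we localize. Let $\zeta(s,y)$ be a cutoff, with $0\le\zeta\le1$, which is supported in the space-time ball of radius $\ell/2$ and equals $1$ exactly on the closed ball $B$ of radius $(1-\ep)\ell/2$. The shell between the two balls occupies a fraction $O(\ep)$ of \emph{each} time slice of $\mathcal C$. For large $N$ put
$$\rho'=\zeta\,(1-\rho)\,\frac{\tilde\rho(Ny)-\rho_0}{1-\rho_0}+\rho'' .$$
Here $\rho''$ is a combination, with coefficients depending on $s$, of $d+1$ fixed bump functions supported in $\ell/2<|y|<\ell$, chosen so that $\int\rho'dy=0$ and $\int y\rho'dy=0$. As $N\to\infty$, $\rho''\to0$ with all its derivatives, and $\partial_s^j\rho'\rightharpoonup0$ uniformly in $s$ for each $j$.

On a ball, Bogovskii's operator is a linear right inverse of the divergence which maps functions of mean zero in $W_0^{j,r}$ to $W_0^{j+1,r}$, for $j\ge0$ and $1<r<\infty$ \cite[Section III.3]{Galdi}. Applying it twice and symmetrizing, we get a symmetric matrix $\A\in W_0^{2,r}(|y|<\ell)$ with $\dv\dv\A=\rho'$. By compactness of the Sobolev embedding, $\A$, $\A_s$ and $\A_{ss}$ tend to zero in $C^1_y$. Set
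\begin{align*}
m'&=-\dv\A_s,\\
S'&=\A_{ss}-g\big(e_d\otimes\dv\A+\dv\A\otimes e_d-\partial_d\A\big)+\sum_i(L_i\otimes L_i)\big(N^{-2}\zeta\,\Gamma_i(Nb_{i+1}\cdot y)\big).
\end{align*}
The last sum appears only in the second case. In it $L_i=b_i\partial_{b_{i+1}}-b_{i+1}\partial_{b_i}$, and $\Gamma_i$ is $1$-periodic with $\Gamma_i''=\sigma_i(\alpha^{-1}\mathbf 1_{(0,\alpha)}-1)$. Since $\dv L_i=0$, that sum is divergence free, and $(\rho',m',S')$ solves \eqref{lin} in the moving frame. In the original frame we add to the state
$$\big(\rho',\ m'+\rho'u_0,\ S'+m'\otimes u_0+u_0\otimes m'+\rho'u_0\otimes u_0\big).$$

Choose first $\ep$, then $\ell$ small and finally $N$ large. Up to uniformly small errors, the new density, velocity and stress are $\rho_0+\zeta(\tilde\rho(Ny)-\rho_0)$, $u_0$ and $\Sigma_0+\zeta(\tilde\Sigma(Ny)-\Sigma_0)$. Moreover $\rho^+=1$ exactly at the points of $B$ with $Ny\in\omega$, and $0<\rho^+<1$ elsewhere. Removing $\partial B$ and the faces of the slabs, we obtain $W$ and $U^+$.

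Finally put $\lambda^+=\lambda+\zeta(\tilde\lambda(Ny)-\lambda_0)+\nu(s)$. With $\nu=0$, the integral of $\ee$ over each slice would change by an arbitrarily small multiple of $\ell^d$, because $\tilde\ee$ has average $\ee_0$ and the shell is thin. So a small continuous $\nu$ restores this integral exactly, and $\lambda^+>0$. This gives (i) and (ii). Since $B$ is a fixed fraction of $\mathcal C$, (iii) follows from the averages of $\tilde\sz$.
\end{proof}

Let $U_0$ be the union of the open time pieces, times $Q$. Given $U_k$, we use Vitali's theorem to cover almost all of it by disjoint cylinders as in Lemma \ref{step}, and we modify the state in each one. Let $U_{k+1}$ be the union of the sets $U^+$. The sets $W$ are not modified again, and we call $\Omega$ their union over all steps.

By (iii), on bounded time intervals $\int_{U_k}\sz$ decays geometrically and the modifications are summable in $L^1$. The limit solves \eqref{lin} with the same initial and boundary conditions, and it satisfies \eqref{exact} for almost every $t$. On the open set $\Omega$ it is continuous, with $\rho=1$ and $\lambda>0$. Almost everywhere outside $\Omega$ we have $\rho=0$, $m=0$ and $S=0$.

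\subsection{Removing the stress in the water}

This last step is the convex integration of De Lellis and Sz\'ekelyhidi \cite{DS1,DS2}. We include it because we need the exact energy. On $\Omega$ write
$$S=u\otimes u+R+pI,\qquad R=\Sigma^\circ+(|\Sigma^\circ|+2\lambda/d)I>0 .$$
Then $\frac12|u|^2+\frac12\tr R=\ee$, and $p$ is integrable on bounded time intervals.

At a point of $\Omega$, let $\mu$ be the largest eigenvalue of $R$, let $b$ be a unit eigenvector for it, and let $\xi\perp b$ be a unit vector. On a small cylinder $\mathcal C$, with $\zeta$ as above, put $\mathcal L=b\partial_\xi-\xi\partial_b$ and
$$F=-\sqrt{\mu/2}\,N^{-2}\zeta\cos(N\xi\cdot y),\qquad w=\mathcal L\partial_\xi F,\qquad S'=u_0\otimes w+w\otimes u_0-(\xi\otimes\mathcal L+\mathcal L\otimes\xi)F_s .$$
Then $\dv w=0$, $w_t+\dv S'=0$ and $\int S'dx=0$. We replace $u$ by $u+w$ and $S$ by $S+S'$, keeping $p$. Up to uniformly small errors, $w=\sqrt{\mu/2}\,\zeta\cos(N\xi\cdot y)\,b$ and $R$ becomes $R-w\otimes w$, which is positive definite. So $\int_{\mathcal C}\tr R$ decreases by a fixed fraction, $\int_{\mathcal C}|w|^2\le C\int_{\mathcal C}\tr R$, and $\int(|u|^2+\tr R)\,dx$ is unchanged at every time.

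We cover and iterate as before. On bounded time intervals the velocities converge in $L^2$ and $R\to0$ in $L^1$. In the limit $S=\chi(u\otimes u+pI)$, which gives \eqref{weak}, and \eqref{exact} becomes $E=\overline E$. This proves Proposition \ref{hp}.

\section{Bounds for the error near the splash}

\begin{proposition}\label{near}
Let $0<D<D_W$ and $c_*>0$. For all small $t_1$ there is an approximate wave on $(0,t_1]$, converging weakly to the splash state as $t\to0$, such that $\E(t)\le E_0-Dt^{d/2}$ and the error is at most $c_*t^{d/2}$, with tolerance $t^{(d+1)/2}$.
\end{proposition}

\subsection{The Wagner profile}

Let $\Lambda=(-\Delta)^{1/2}$ on $\R^{d-1}$. For a compactly supported function $F$ define $F_1=(\frac32-\frac12y\cdot\nabla)F$ and $F_2=(\frac12-\frac12y\cdot\nabla)F_1$, so that $\partial_t^i[t^{3/2}F(y/\sqrt t)]=t^{3/2-i}F_i(y/\sqrt t)$. Put
$$H=q-V+2\Lambda F,\qquad \mathcal D(F)=V\int F_1-\int F_1\Lambda F_1 .$$
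These will be the rescaled gap between the sheets and the rescaled loss of energy.

\begin{lemma}\label{profile}
There are $D_W>0$ and a sequence of profiles $F\in C_c^\infty$, each with $\inf H>0$, along which $\mathcal D(F)\to D_W$ and $\int|F_2|H\to0$.
\end{lemma}

\begin{proof}
We begin with Wagner's solution \cite{Wagner,SK}, $F^W=c_W(1-|B^{-1}y|^2)_+^{3/2}$. We claim that $c_W>0$ and $B>0$ can be chosen so that the corresponding $H^W$ is continuous, nonnegative and zero on the support of $F^W$.

For $d=2$ we use
$$\Lambda(1-y^2)_+^{3/2}=\tfrac32(1-2y^2)+3|y|(y^2-1)_+^{1/2},$$
and we take $B^2=4V/\kappa$ and $c_W=VB/3$.

For $d=3$ take $B$ diagonal in the principal axes of $q$. The Radon transform of $F^W$ in the direction $\omega$ is a constant times $|B\omega|^{-1}(1-s^2/|B\omega|^2)_+^2$. The inversion formula gives, with $\sigma=\omega\cdot y/|B\omega|$ and $k$ a positive multiple of $c_W$,
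$$2\Lambda F^W=-k\int_{S^1}|B\omega|^{-3}(3\sigma^2-1)\mathbf 1_{|\sigma|<1}\,d\omega .$$
We require $q(y)=3k\int|B\omega|^{-5}(\omega\cdot y)^2d\omega$ and $V=k\int|B\omega|^{-3}d\omega$. This is possible: the ratio of the two coefficients of this diagonal form takes every positive value as $B_{22}/B_{11}$ varies, and then $k$ and the size of $B$ are determined by scaling. Thus $H^W=k\int|B\omega|^{-3}(3\sigma^2-1)\mathbf 1_{|\sigma|\ge1}d\omega$, which proves the claim.

On the support we have $2\Lambda F^W_1=(1-\frac12y\cdot\nabla)(V-q)=V$. Also $F_1^W=\frac32c_W(1-|B^{-1}y|^2)_+^{1/2}$. Hence $D_W:=\mathcal D(F^W)=\frac V2\int F_1^W>0$, and $D_W=\pi V^3/(2\kappa)$ when $d=2$.

Now let $F$ be the convolution with $k_\delta$ of the Wagner solution for the speed $V+\delta$. Since $q*k_\delta-q$ is a constant of size $O(\delta^2)$, we have $H\ge\delta/2$ for small $\delta$. As $\delta\to0$, $F\to F^W$ in $W^{2,1}\cap H^{3/2}$ with uniformly bounded supports, and $H\to0$ uniformly on the support of $F$. The lemma follows.
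\end{proof}

We fix a profile with $\mathcal D(F)>D$ and $\int|F_2|H<c_*$. Constants may now depend on $F$.

\subsection{The first approximation}

We reflect $M$ together with the flow, and we keep the name $M$. Since $u$ is divergence free and curl free, with $u_d=0$ on the bottom, its reflection is smooth. So $X^0$ and $\pi^0+G(X^0)$ are smooth on the reflected manifold, whose boundary is entirely free. Everything we do at the splash point is also done at its mirror image. We give $M$ the flat metric induced by $\iota=X^0(0)$, and $\nu$ is the outer normal.

Extend $X^0$ and $\pi^0+G(X^0)$ smoothly and symmetrically to $t>0$. Up to errors $O(t^\infty)$ we still have
\begin{equation}\label{ghost}
\det\nabla X^0=1,\qquad X^0_{tt}+\nabla G(X^0)=-(\cof\nabla X^0)\nabla\pi^0,\qquad\pi^0|_{\partial M}=0,
\end{equation}
and the energy of $X^0$ is $E_0$. The two sheets of $X^0$ overlap for $t>0$.

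Let $\Phi(t)$ be harmonic in $M$, with boundary values $t^{3/2}F(y/\sqrt t)$ on both sheets near the splash point and zero elsewhere. Define
$$X^1=X^0-\nabla\Phi,\qquad P=\Phi_{tt}.$$
The boundary values have an extension supported at scale $\sqrt t$. The $W^{j,r}$ estimates for the Dirichlet problem, and interpolation when $r=\infty$, give
\begin{equation}\label{Phi}
\|\nabla^j\partial_t^i\Phi\|_{L^r}\le Ct^{\frac32-i-\frac j2+\frac d{2r}},\qquad j\ge1,\quad i\le2,\quad1<r\le\infty .
\end{equation}
In particular $X^1-\iota=O(t)$ and $\nabla X^1-I=O(\sqrt t)$.

We fix a small $\ep>0$, to be chosen at the end. We write $A\lesssim B$ if $A\le Ct^{-C'\ep}B$ with $C'$ independent of $\ep$. With $\lesssim$ in place of $\le$, \eqref{Phi} holds also for $r=1$.

Let $\mathbf F$ be the Poisson extension of $F$ to the half-space, so that $|\nabla^j\mathbf F(Y)|\le C(1+|Y|)^{1-d-j}$. On each sheet let $\Phi^\flat$ be $t^{3/2}\mathbf F(y/\sqrt t,|z-f_\pm(y)|/\sqrt t)$ times a fixed cutoff. It has the same boundary values as $\Phi$. Since $\nabla f_\pm=O(|y|)$, we have $\|\Delta\Phi^\flat\|_{L^r}\le Ct^{1+d/(2r)}$. Taking $r>d$ we get $\nabla\Phi=\nabla\Phi^\flat+o(t)$ uniformly.

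Near the splash point, the two sheets of $X^1(M)$ are therefore bounded by graphs $z=g_\pm(t,y)$. For each fixed $R$, on $|y|\le R\sqrt t$,
\begin{equation}\label{gap}
g_+-g_-=tH(y/\sqrt t)+o(t),\qquad|\nabla g_\pm|\le C\sqrt t .
\end{equation}
For $|y|\ge R\sqrt t$ we have $g_+-g_-\ge q(y)/2-Ct$, which exceeds $t$ if $R$ is large. So the two sheets stay at a distance at least $t/C$.

We now compute the force. For a smooth map $Y$ and a Lipschitz function $\pi$, Piola's identity gives
\begin{equation}\label{piola}
-\int_M(\cof\nabla Y)\nabla\pi\cdot\vp(Y)=\int_M\pi\,(\dv\vp)(Y)\det\nabla Y-\int_{\partial M}\pi\,\vp(Y)\cdot(\cof\nabla Y)\nu .
\end{equation}
Take $Y=X^1$ and $\pi=P$. The boundary term is
$$\int\big[P_+\,\vp(y,g_+)\cdot(-\nabla g_+,1)-P_-\,\vp(y,g_-)\cdot(-\nabla g_-,1)\big]dy .$$
Here $P_\pm(y)=P_b(y+O(t))=P_b(y)+O(1)$, where $P_b=t^{-1/2}F_2(y/\sqrt t)$. Its main part is
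$$\mathcal S(\vp)=\int P_b(y)\,\big[\vp(y,g_+)-\vp(y,g_-)\big]\cdot n\,dy .$$
The bracket, multiplied by $n$, is the integral of $n\cdot(\nabla^s\vp)n$ across the gap. By \eqref{gap},
\begin{equation}\label{strut}
|\mathcal S(\vp)|\le t^{d/2}\Big(\int|F_2|H+o(1)\Big)\|\nabla^s\vp\|_{L^\infty}.
\end{equation}
The rest of the boundary term has a bounded density supported in $|y|\le C\sqrt t$. Also
$$\|(\cof\nabla X^1-I)\nabla P\|_{L^1}\le Ct\|\nabla P\|_{L^1}+C\|\nabla^2\Phi\|_{L^2}\|\nabla P\|_{L^2}\le Ct^{(d-1)/2}.$$
We conclude that
\begin{equation}\label{first}
-\int_M\nabla P\cdot\vp(X^1)=\int_MP\,(\dv\vp)(X^1)\det\nabla X^1+\mathcal S(\vp)+\int_M\vp(X^1)\cdot d\mu_t ,
\end{equation}
where $\mu_t$ is a vector measure on $M$, smooth in $t>0$, with total mass at most $Ct^{(d-1)/2}$.

\subsection{The second approximation}

The force $\mu_t$ is too large to be left in the error, so we cancel it by a further displacement. Let $s=t^{1/2+\ep}$. For $b\in M$ let $k(t,a,b)$ be $k_s(a-b)$, computed in a flat chart around $b$ and normalized so that $\int_Mk\,da=1$. Define
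$$\xi_2(t,a)=-\int_Mk(t,a,b)\,d\bar\mu_t(b),\qquad\bar\mu_t=\int_0^t(t-t')\mu_{t'}\,dt' .$$
We have $|\nabla_a^j\partial_t^ik|\le Ct^{-i}s^{-d-j}$, and $\int_M\partial_t^ik\,da=0$ for $i\ge1$. Therefore, for $i\le2$, $1\le r\le\infty$ and $\gamma=1-\ep$,
\begin{gather}
\|\nabla^j\partial_t^i\xi_2\|_{L^r}\lesssim t^{\frac32-i-\frac j2+\frac d{2r}},\label{xi2}\\
\Big|\int_M\partial_t^2\xi_2\cdot\psi+\int_M\psi\cdot d\mu_t\Big|\le Ct^{\frac{d-1}2}s^\gamma\|\psi\|_{C^\gamma}=o(t^{d/2})\|\psi\|_{C^\gamma}.\label{cancel}
\end{gather}
The last equality holds because $(1-\ep)(1+2\ep)>1$.

Next we restore incompressibility. We look for $X=X^1+\xi_2+\nabla\Psi$ with $\Psi|_{\partial M}=0$ and $\det\nabla X=1$. Put $\xi=X-X^0$ and $\mathcal B=\int_0^1(\cof(\nabla X^0+\theta\nabla\xi)-I)\,d\theta$. Since $\Delta\Phi=0$ and cofactor matrices are divergence free, the equation can be written in the two forms
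\begin{equation}\label{MA}
\Delta\Psi+\dv\xi_2+O(t^\infty)=-\mathcal B:\nabla\xi=-\dv(\mathcal B^T\xi).
\end{equation}
The matrix $\mathcal B$ is a polynomial without constant term in $\nabla X^0-I$ and $\nabla\xi$. In $C^{1/4}$ we have $\|\nabla^2\Phi\|\le Ct^{3/8}$ and $\|\nabla\xi_2\|\lesssim t^{7/8}$. By Schauder's estimates and the contraction principle, for small $t$ there is a unique small solution, and $\|\Psi\|_{C^{2,1/4}}\le Ct^{3/4}$. It is symmetric, and it is smooth for $t>0$ by the implicit function theorem and elliptic regularity. In particular $\|\mathcal B\|_{L^\infty}+\|\nabla\xi\|_{L^\infty}\le C\sqrt t$.

We claim that for $i\le2$ and $1<r<\infty$
\begin{equation}\label{Psi}
\|\nabla^2\partial_t^i\Psi\|_{L^r}\lesssim t^{1-i+\frac d{2r}},\qquad\|\nabla\partial_t^i\Psi\|_{L^r}\lesssim t^{\frac32-i+\frac d{2r}} .
\end{equation}
We argue by induction on $i$, differentiating \eqref{MA} $i$ times. For the first bound we use the first form and the $W^{2,r}$ estimate. The terms with $\nabla^2\partial_t^i\Psi$ on the right have coefficients $O(\sqrt t)$ and are absorbed. Each of the other products has at least two factors of the form $\partial_t^j\nabla\xi$ or $\partial_t^j(\nabla X^0-I)$. These factors are $\lesssim t^{1/2-j+d/(2r')}$ in every $L^{r'}$, $1<r'<\infty$, and $O(t^{1/2-j})$ in $L^\infty$, respectively. H\"older's inequality gives the bound. For the second bound we use the second form and the $W^{1,r}$ estimate in the same way, with one factor $\partial_t^j\xi$, which is $\lesssim t^{1-j+d/(2r')}$ in $L^{r'}$.

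By interpolation, $\|X-X^1\|_{L^\infty}\lesssim t^{3/2}$. So, for $\ep$ and $t$ small, $X(t)$ is a volume preserving embedding whose two sheets are at a distance at least $t/C$. We write $\chi$ for the indicator of $X(t,M)$.

\subsection{Computing the energy and the error}

Let $E[X]=\int_M(\frac12|X_t|^2+G(X))$. By \eqref{Phi}, \eqref{xi2} and \eqref{Psi},
$$E[X]=E_0-\int_MX^0_t(0)\cdot\nabla\Phi_t+\frac12\int_M|\nabla\Phi_t|^2+o(t^{d/2}).$$
The field $X^0_t(0)$ is divergence free, so the first integral is $t^{d/2}(V\int F_1+o(1))$. By Dirichlet's principle, the next term is at most $\frac12\int|\nabla\Phi^\flat_t|^2=t^{d/2}(\int F_1\Lambda F_1+o(1))$. Thus
\begin{equation}\label{energy}
E[X]\le E_0-(\mathcal D(F)-o(1))\,t^{d/2}.
\end{equation}

Let $|\vp|\le1$ and $|\nabla^s\vp|\le1$, so that $\|\vp\|_{C^\gamma}\le C$. By symmetry, $X$ and $X^0$ send each point to the same side of the bottom, and so $\nabla G(X)=\nabla G(X^0)$. Hence
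$$\mathcal R(\vp):=\int_M\big(X_{tt}+\nabla G(X)\big)\cdot\vp(X)=\int_M\big(X^0_{tt}+\nabla G(X^0)-\nabla P+\partial_t^2\xi_2+\nabla\Psi_{tt}\big)\cdot\vp(X).$$
We change the argument of $\vp$ in each term.
\begin{itemize}
\item In the terms with $X^0$ we replace $\vp(X)$ by $\vp(X^0)$. The cost is $C\|\xi\|_{L^1}^\gamma\lesssim t^{1+d/2}$.
\item In the term with $\nabla P$ we replace it by $\vp(X^1)$. The cost is $C\|\nabla P\|_{L^1}\|X-X^1\|_{L^\infty}^\gamma\lesssim t^{(d+1)/2}$.
\item In the last two terms, and in the last term of \eqref{first}, we use $\vp(\iota)$. These forces have mass $\lesssim t^{(d-1)/2}$ and the displacement is $O(t)$, so the cost is $\lesssim t^{(d+1)/2}$.
\end{itemize}
For small $\ep$ all these costs are $o(t^{d/2})$. Using \eqref{ghost}, \eqref{piola}, \eqref{first} and \eqref{cancel} we arrive at
\begin{equation}\label{R}
\mathcal R(\vp)=\int_\D p\dv\vp+\mathcal S(\vp)+o(t^{d/2}).
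\end{equation}
Here $p$ is the sum of the images of the measures $\pi\det\nabla Y\,da$ under $Y$, for the three pairs
$$(\pi,Y)=(\pi^0,X^0),\quad(P,X^1),\quad(-\Psi_{tt},\iota).$$
We have $\|p\|_{L^1}\lesssim1$ and $\|p\|_{L^\infty}\le t^{-C}$.

It remains to see that $p$ is carried almost entirely by the water. Since $X$ is $C^1$ close to $\iota$, the point $Y(a)$ belongs to $X(M)$ unless $\dist(a,\partial M)\le\ell:=C\|X-Y\|_{L^\infty}$. On this boundary layer,
$$\int|\pi|\le C\ell\Big(\int_{\partial M}|\pi|+\int_{\dist(a,\partial M)\le\ell}|\nabla\pi|\Big).$$
For the three pairs the right side is $\lesssim t\cdot t$, $t^{3/2}\cdot t^{d/2-1}$ and $t\cdot t^{(d-1)/2}$, respectively. As $d\le3$, we obtain for small $\ep$
\begin{equation}\label{void}
\int|p|\,\big(1-\chi+t^{(d+1)/2}\big)=o(t^{d/2}).
\end{equation}

\subsection{Smoothing the density}\label{smoothing}

Consider the paths $Z=X(t,a)+t^N\omega$, where $\omega$ is a standard Gaussian vector and $N$ is large. Their superposition is a smooth approximate wave with $\rho=\chi*\mathcal G\in(0,1)$, where $\mathcal G$ is the Gaussian of width $t^N$. It converges weakly to the splash state, and $\E\le E[X]+o(t^{d/2})$.

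Let $\vp$ satisfy \eqref{test} with $\vartheta=t^{(d+1)/2}$. The field $X_t\circ X^{-1}$ has an extension $U$ with $\|U\|_{C^{1/2}}\le t^{-C}$, and we use it in \eqref{super}. The last term there is $o(t^{d/2})$ for large $N$, and the first one is $\mathcal R(\vp*\mathcal G)+o(t^{d/2})$. Moreover
$$|\dv(\vp*\mathcal G)|\le1-\chi*\mathcal G*\mathcal G+\vartheta,\qquad\|\chi*\mathcal G*\mathcal G-\chi\|_{L^1}\le Ct^N .$$
By \eqref{R}, \eqref{strut} and \eqref{void}, the error is at most $t^{d/2}(\int|F_2|H+o(1))$. Together with \eqref{energy}, this proves Proposition \ref{near}.

\section{Bounds for the error for all time}

The next proposition says that a small stress can prevent every singularity and every further collision.

\begin{proposition}\label{far}
Let $\rho_0,m_0$ be smooth and symmetric, with $0<\rho_0<1$, and let $0<\eta\le1$. There is an approximate wave with these data on an interval $[0,t_*]$, $1\le t_*\le2$, such that $\E(t)\le\E(0)+\eta$ and the error is at most $\eta$, with zero tolerance.
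\end{proposition}

It is enough to obtain both bounds with $C\eta$, where $C$ depends only on the tank. We replace $G$ by a smooth, even, nonnegative function of $x_d$ which is $\eta$-close to it in $W^{1,1}$. This changes $\E$ and the error by at most $\eta$.

We use variational time steps, in the spirit of \cite{GW}. They involve a large parameter $A$, which starts at a value $A_0$ and increases from step to step. Constants $C_*$ may depend on $\rho_0$, $m_0$ and $\eta$, but not on $A$, and we take $A_0$ large in terms of them. Set
$$\tau=A^{-10},\qquad h=A^{-40},\qquad\delta=\frac\eta{\log A},$$
$$E_1=\E(0)+1,\qquad c_0=e^{-2(E_1/\eta+2)}\min(1-\rho_0).$$
For a Lipschitz field $w$, let $n_\rho(w)$ be the least $n\ge0$ such that
$$\nabla^sw\ge-nI,\qquad\dv w\ge-n(1-\rho)\qquad\text{a.e.},$$
and define
$$\N(w)=\eta\,n_\rho(w)+\delta\|\nabla w\|_{L^\infty}.$$
This functional is convex, positively homogeneous and lower semicontinuous in $L^2$. Each step starts from a smooth state $(\rho,u)$ with
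\begin{equation}\label{ind}
\rho>0,\qquad1-\rho\ge c_0,\qquad|\nabla\rho|\le A^{41},\qquad\N(u)\le A,\qquad\E\le E_1 .
\end{equation}
This holds initially if $A_0$ is large.

\subsection{One step}

Let $w$ minimize $\frac12\int\rho|w-u|^2+\tau\N(w)$. Then $\int\rho(u-w)\cdot\psi\le\tau\N(\psi)$ for every Lipschitz $\psi$, with equality for $\psi=w$. Comparison with $u$ gives $\N(w)\le A$ and $\int\rho|u-w|^2\le2\tau A$. Since $1-\rho$ is continuous and positive, $\limsup_{a\to0}\N(w*k_a)\le\N(w)$. After a slight mollification we thus have a smooth symmetric field, still called $w$, with $\N(w)\le A+\tau$ and
\begin{gather}
\int\rho|u-w|^2\le3\tau A,\qquad\frac12\int\rho|w|^2\le\frac12\int\rho|u|^2-\tau\N(w)+\tau^2,\label{drop}\\
\int\rho(u-w)\cdot\psi\le\tau\N(\psi)+\tau^2\|\psi\|_{L^\infty}.\label{sub}
\end{gather}
The gradients of $u$ and $w$ are at most $A^2$, and the fields themselves are at most $C_*A^2$.

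We let the particles fly along $Y_s(x)=x+sw-\frac12s^2\nabla G(x)$ for a time $\tau$, and then we mollify. That is, $\rho^\flat$ is the image of $\rho$ under $Y_\tau$, and
$$u^\flat=(w-\tau\nabla G)\circ Y_\tau^{-1},\qquad\rho^+=\rho^\flat*k_h,\qquad u^+=u^\flat*k_h .$$
To join $(\rho,u)$ to $(\rho^+,u^+)$ we superpose, with the measure $\rho(x)k_1(\omega)\,dx\,d\omega$, the paths
$$Z=Y_s+\tau\beta_1\,(u-w)+\beta_2\,h\omega+\tau\beta_3\,\big[u^+(Y_\tau+h\omega)-u^\flat(Y_\tau)\big],\qquad0\le s\le\tau .$$
The $\beta_i$ are fixed smooth functions of $s/\tau$. The function $\beta_1$ vanishes on $[\frac12,1]$, with $\beta_1(0)=0$ and $\beta_1'(0)=1$. The other two vanish on $[0,\frac12]$, with $\beta_2(1)=\beta_3'(1)=1$ and $\beta_2'(1)=\beta_3(1)=0$.

The initial velocity is $u$, the final position is $Y_\tau+h\omega$ and the final velocity is $u^+(Z)$. So the superposition has the required end states. For each $\omega$ we have $\nabla_xZ=I+O(\tau A^2)$, and hence the density $\rho_s$ stays in $(0,1)$. The last bracket is $O(hA^2)$. By \eqref{drop}, the energy during the step is at most $\E+C_*\sqrt{\tau A}$, and at the end
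\begin{equation}\label{Edrop}
\E^+\le\E-\tau\N(w)+C_*\tau^2 .
\end{equation}

\subsection{Estimates for the error}

For $s\ge\tau/2$ we have $|Z_{ss}+\nabla G(Z)|\le C_*(\tau A^2+h\tau^{-2})$. With $U=(w-s\nabla G)\circ Y_s^{-1}$ we also have $|Z_s-U(Z)|\le Ch/\tau$. By \eqref{super} the error is at most $\eta$.

For $s\le\tau/2$ the paths do not depend on $\omega$, so the last term of \eqref{super} can be taken to be zero. Also
$$Z_{ss}+\nabla G(Z)=\tau^{-1}\beta_1''\,(u-w)+O(C_*\tau A^2).$$
Let $\vp$ satisfy \eqref{test} for $\rho_s$, with $\vartheta=0$. Put $h'=A^{-50}$ and $\psi=(\vp*k_{h'})\circ Z$. By \eqref{korn},
$$|\psi-\vp(Z)|\le CA^{-25},\qquad|\nabla\psi|\le C\log A,\qquad|\nabla^s\psi|\le1+C\tau A^2\log A\le2 .$$
Since $\tau A^2$ is much smaller than $c_0$, we have $1-\rho_s(Z)\le2(1-\rho)$. Using the bound on $\nabla\rho$,
$$|\dv\psi|\le2(1-\rho)+4h'A^{41}+C\tau A^2\log A\le3(1-\rho).$$
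Therefore $\N(\pm\psi)\le3\eta+C\delta\log A\le C\eta$. Now \eqref{sub} gives $\tau^{-1}|\int\rho(u-w)\cdot\vp(Z)|\le C\eta$, and so the error is at most $C\eta$.

\subsection{Estimates for the growth of $A$}

Write $n=n_\rho(w)$ and $l=\|\nabla w\|_{L^\infty}$. We have $\det\nabla Y_\tau=1+\tau\dv w+O(\tau^2A^4)$, and so
\begin{equation}\label{theta}
1-\rho^\flat(Y_\tau)\ge(1-\rho)\big(1-\tau(n+1)\big).
\end{equation}
Since $\tau^2l^3\le\tau$,
$$(\nabla u^\flat)(Y_\tau)=\nabla w-\tau(\nabla w)^2+O(C_*\tau).$$
Write $\nabla w=\mathsf S+\mathsf A$, with $\mathsf S$ symmetric and $\mathsf A$ antisymmetric. The symmetric part of $(\nabla w)^2$ is $\mathsf S^2+\mathsf A^2$, which is at most $\mathsf S^2$. So the vorticity does not enter the lower bounds; this is the reason for making $n_\rho$ one-sided.

The eigenvalues of $\mathsf S$ are at least $-n$, which implies $\tr\mathsf S^2\le C(n^2+(\dv w)^2)$. The function $x-C\tau x^2$ is increasing for $|x|\le dA^2$. It follows that
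$$\nabla^su^\flat\ge-(n+\tau n^2+C_*\tau)I,\qquad(\dv u^\flat)(Y_\tau)\ge-n(1-\rho)-C_*\tau(1+n^2).$$
Using \eqref{theta} and $1-\rho\ge c_0$, we get
$$n_{\rho^\flat}(u^\flat)\le n+C_*\tau(1+n^2),\qquad\|\nabla u^\flat\|_{L^\infty}\le l+C_*\tau(1+l^2).$$
The inequalities which define $n_\rho$ are linear in $(\rho,w)$, so these bounds also hold for $(\rho^+,u^+)$. Moreover $|\nabla\rho^+|\le C/h\le A^{41}$. Since $\eta n+\delta l\le A+\tau$ and $\delta$ decreases as $A$ grows, the conditions on $\nabla\rho$ and $\N$ in \eqref{ind} hold at the next step with
$$A^+=A\big(1+C_*\tau(1+n+l)\big).$$

We stop at the first step which reaches time $1$. Summing \eqref{Edrop} over the steps taken so far, we find
$$\E\le\E(0)+\min(\eta,1),\qquad\sum\tau\N(w)\le E_1 .$$
In particular $\sum\tau(n+1)\le E_1/\eta+2$. By \eqref{theta} and the choice of $c_0$, the bound $1-\rho\ge c_0$ is preserved, and the induction closes. Finally $n+l\le2\eta^{-1}\N(w)\log A$, so
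$$\log\log A^+-\log\log A\le C_*\big(\tau+\tau\N(w)\big).$$
The right side has a bounded sum. Hence $A$ stays bounded, $\tau$ stays bounded below, and we reach time $1$ in finitely many steps. This proves Proposition \ref{far}.

\section{Proof of Theorems \ref{main} and \ref{second}}

\subsection{Existence after the splash}

Let $K$ be the constant of Proposition \ref{hp}. Choose $D<D'<D_W$ and $c_*=(D'-D)/(4K)$. Apply Proposition \ref{near} with $D'$ and $c_*$, taking $t_1\le1$. On $(0,t_1]$ we have $c=c_*t^{d/2}$, the quotient $c/\vartheta=c_*t^{-1/2}$ is integrable, and
$$\E(t)+K\Big(c(t)+\int_0^tc\Big)\le E_0-D't^{d/2}+2Kc_*t^{d/2}<E_0-Dt^{d/2}.$$
From time $t_1$ we apply Proposition \ref{far} infinitely many times, with $2^{-j}\eta$ in place of $\eta$ at the $j$-th application. This extends the approximate wave to $(0,\infty)$. For $t>t_1$,
$$\E(t)+K\Big(c(t)+\int_0^tc\Big)\le E_0-D't_1^{d/2}+Kc_*t_1^{d/2}+(1+3K)\eta<E_0-Dt_1^{d/2},$$
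provided that $\eta$ is small. So \eqref{budget} holds for every $\overline E$ as in Theorem \ref{main}. Proposition \ref{hp} gives a weak solution on $[0,\infty)$ which starts from the splash state. The classical wave satisfies \eqref{weak} on $[-T,0]$, and the two solutions have the same data at $t=0$. Joining them proves Theorem \ref{main}.

For Theorem \ref{second} we may assume $\ep\le1$. We apply the smoothing of section \ref{smoothing} to the classical wave itself, on a short interval $(0,t_1]$. Now $\mathcal R(\vp)=\int p\dv\vp$, with $p$ bounded and supported in the water. So the error is at most $Ct^{(d+1)/2}$, with tolerance $t^{(d+1)/2}$, and $\E\le E_0+Ct$. We continue by Proposition \ref{far} as above. For small $t_1$ and $\eta$, \eqref{budget} holds with $\overline E=E_0+\ep$, and Proposition \ref{hp} finishes the proof.

\subsection{Uniqueness before the splash}

We close with the uniqueness statement mentioned in the introduction. It is not used above. It is the usual relative energy argument (compare \cite{BDS}), with a Rayleigh--Taylor term of the kind used in \cite{IPTT}, and we claim no novelty for it.

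\begin{proposition}\label{ws}
Suppose that, for $t<0$, a classical wave has a connected vacuum region, its pressure is positive in the water, and its pressure gradient does not vanish on the free surface. Then every weak solution with the same data at $t=-T$ and with $E(t)\le E_0$ a.e.\ coincides with it for $t<0$.
\end{proposition}

The conditions on the pressure hold whenever $g>0$ and the water is connected and rests on the bottom. Indeed $\Delta p=-|\nabla u|^2\le0$ and $\partial_dp=-g$ on the bottom, so the maximum principle and Hopf's lemma apply.

\begin{proof}
Fix a compact interval in $[-T,0)$ which starts at $-T$, and let $\chi^*$ be the indicator of the classical wave. Since the vacuum is connected, the classical velocity has a Lipschitz, piecewise smooth, divergence free extension $v$ which is tangent to the walls. Extend the classical pressure to a smooth function $\pi$ which is negative in the vacuum. Then $|\pi|$ is comparable to the distance to the free surface.

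Put $D_t=\partial_t+v\cdot\nabla$ and $r=D_tv+ge_d+\nabla\pi$. The field $r$ vanishes in the classical water region, and $|r|+|D_t\pi|\le C|\pi|$ everywhere. For a weak solution $(\chi,u)$ define
$$\mathcal H(t)=\frac12\int\chi|u-v|^2+\int|\chi-\chi^*||\pi|=\frac12\int\chi|u-v|^2+\int(\chi^*-\chi)\pi .$$
We test the second equation of \eqref{weak} with $v$, and the first one with $\frac12|v|^2-gx_d-\pi$. Both are admissible after reflection and mollification. For almost every $t$ we obtain
$$\mathcal H(t)=E(t)-E_0+\int_{-T}^t\!\int\Big[-\chi(u-v)\otimes(u-v):\nabla v-\chi(u-v)\cdot r+(\chi^*-\chi)D_t\pi\Big].$$
Since $\chi|r|^2\le C|\chi-\chi^*||\pi|$, this gives $\mathcal H(t)\le C\int_{-T}^t\mathcal H$. Hence $\mathcal H=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BDS} Y. Brenier, C. De Lellis, L. Sz\'ekelyhidi Jr. Weak-strong uniqueness for measure-valued solutions. \emph{Comm. Math. Phys.} 305 (2011).
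\bibitem{CCF} A. Castro, D. C\'ordoba, D. Faraco. Mixing solutions for the Muskat problem. \emph{Invent. Math.} 226 (2021).
\bibitem{CCFGG} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano. Finite time singularities for the free boundary incompressible Euler equations. \emph{Ann. of Math.} 178 (2013).
\bibitem{Stab} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, J. G\'omez-Serrano. Structural stability for the splash singularities of the water waves problem. \emph{Discrete Contin. Dyn. Syst.} 34 (2014). arXiv:1401.6419.
\bibitem{CCFGL} A. Castro, D. C\'ordoba, C. Fefferman, F. Gancedo, M. L\'opez-Fern\'andez. Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves. \emph{Ann. of Math.} 175 (2012).
\bibitem{CFM} A. Castro, D. Faraco, F. Mengual. Localized mixing zone for Muskat bubbles and turned interfaces. \emph{Ann. PDE} 8 (2022).
\bibitem{CS} D. Coutand, S. Shkoller. On the finite-time splash and splat singularities for the 3-D free-surface Euler equations. \emph{Comm. Math. Phys.} 325 (2014).
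\bibitem{DS1} C. De Lellis, L. Sz\'ekelyhidi Jr. The Euler equations as a differential inclusion. \emph{Ann. of Math.} 170 (2009).
\bibitem{DS2} C. De Lellis, L. Sz\'ekelyhidi Jr. On admissibility criteria for weak solutions of the Euler equations. \emph{Arch. Ration. Mech. Anal.} 195 (2010).
\bibitem{FIL} C. Fefferman, A. D. Ionescu, V. Lie. On the absence of splash singularities in the case of two-fluid interfaces. \emph{Duke Math. J.} 165 (2016).
\bibitem{Galdi} G. P. Galdi. \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations}. Second edition, Springer, 2011.
\bibitem{GW} W. Gangbo, M. Westdickenberg. Optimal transport for the system of isentropic Euler equations. \emph{Comm. Partial Differential Equations} 34 (2009).
\bibitem{GKS} B. Gebhard, J. J. Kolumb\'an, L. Sz\'ekelyhidi Jr. A new approach to the Rayleigh--Taylor instability. \emph{Arch. Ration. Mech. Anal.} 241 (2021).
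\bibitem{Adm} \emph{Global existence of admissible weak solutions for the incompressible Euler equations}. Preprint, arXiv:2612.15427 (2026).
\bibitem{HOW} S. D. Howison, J. R. Ockendon, S. K. Wilson. Incompressible water-entry problems at small deadrise angles. \emph{J. Fluid Mech.} 222 (1991).
\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru, M. A. Taylor. Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations. arXiv:2309.05625.
\bibitem{Lannes} D. Lannes. \emph{The Water Waves Problem: Mathematical Analysis and Asymptotics}. Amer. Math. Soc., 2013.
\bibitem{SK} Y.-M. Scolan, A. A. Korobkin. Three-dimensional theory of water impact. Part 1. Inverse Wagner problem. \emph{J. Fluid Mech.} 440 (2001).
\bibitem{SW} L. Sz\'ekelyhidi Jr., E. Wiedemann. Young measures generated by ideal incompressible fluid flows. \emph{Arch. Ration. Mech. Anal.} 206 (2012).
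\bibitem{Wagner} H. Wagner. \"Uber Sto\ss- und Gleitvorg\"ange an der Oberfl\"ache von Fl\"ussigkeiten. \emph{Z. Angew. Math. Mech.} 12 (1932).
\bibitem{Wie} E. Wiedemann. Existence of weak solutions for the incompressible Euler equations. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 28 (2011).
\bibitem{Wu} S. Wu. Well-posedness in Sobolev spaces of the full water wave problem in 2-D. \emph{Invent. Math.} 130 (1997).
\end{thebibliography}

\end{document}
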